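# The law of large numbers in cone-mixing random environments, without rates or moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comets and Zeitouni proved a law of large numbers for random walks in cone-mixing environments. They assumed Kalikow's condition, and a balance between the mixing rate and the moments of approximate regeneration times. We remove the second assumption, which answers a question they raised. More generally, we prove that $X_n/n$ converges almost surely in every stationary environment that is cone mixing in all directions. This requires no mixing rate, no ballisticity condition and no ellipticity. The same holds for finitary factors of i.i.d. fields whose coding radius has a moment of order greater than $d$. For elliptic walks the limit has at most two nonzero values, and these point in opposite directions.

## 1. Setting and results

Fix $d\ge1$, a finite set of steps $\mathcal E\subset\mathbb Z^d$, and $b\ge1$ with $|e|\le b$ for all $e\in\mathcal E$. Let $\Sigma$ be the set of probability vectors on $\mathcal E$. The space $\Omega=\Sigma^{\mathbb Z^d}$ is compact and metrizable. Let $P$ be a probability measure on $\Omega$, with expectation $E$, that is invariant under the shifts $(\theta_x\omega)_y=\omega_{x+y}$.

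Under $P^x_\omega$ the Markov chain $(X_n)$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. The annealed law is $\mathbb P=P\otimes P^0_\omega$. Write $\mathcal F(A)=\sigma(\omega_x:x\in A\cap\mathbb Z^d)$.

For a unit vector $\ell$, $r\in\mathbb R$ and $\zeta\in(0,1)$, put
$$C_{r,\zeta}=r\ell+\{y\in\mathbb R^d:y\cdot\ell\ge\zeta|y|\},$$
$$\phi_\zeta(r)=\sup\big\{|P(B\mid A)-P(B)|:\ A\in\mathcal F(\{x\cdot\ell\le0\}),\ P(A)>0,\ B\in\mathcal F(C_{r,\zeta})\big\}.$$

We use either of two hypotheses on the dependence.

* **(CM$_\ell$) Cone mixing.** For each $\zeta\in(0,1)$, $\phi_\zeta(r)\to0$ as $r\to\infty$.
* **(FF) Finitary factor.** There are an i.i.d. field $\xi=(\xi_x)_{x\in\mathbb Z^d}$ and measurable maps $\Phi,R$ with $\omega_x=\Phi(\theta_x\xi)$ and $R_x=R(\theta_x\xi)\in\{0,1,\dots\}$ a.s. For each $n$, the variables $1_{\{R_x=n\}}$ and $\omega_x1_{\{R_x=n\}}$ depend only on $\xi$ in $Q(x,n)=x+[-n,n]^d$. Finally, $E[R_0^{d+\chi}]<\infty$ for some $\chi>0$.

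Some statements also use one of the following.

* **(E$_\ell$)** There is $a\in\mathcal E$ with $a\cdot\ell>0$ and $\omega_0(a)>0$ a.s.
* **(UE$_\ell$)** There are $a\in\mathcal E$ and $\kappa>0$ with $a\cdot\ell>0$ and $\omega_0(a)\ge\kappa$ a.s.
* **(K$_\ell$)** There is $\delta>0$ such that the exit time $T_U$ of every finite $U\ni0$ satisfies $\mathbb E T_U<\infty$ and $\mathbb E[X_{T_U}\cdot\ell]\ge\delta\,\mathbb ET_U$.

Condition (CM$_\ell$) is assumption (A1) of Comets and Zeitouni [CZ], without ergodicity. Their ellipticity assumption (A2) implies (UE$_\ell$). Together with their conditional Kalikow condition (A3), it implies (K$_\ell$); see Section 5.

### Previous results

*Cone mixing.* The main theorem of [CZ] gives $X_n/n\to v$ with $v\cdot\ell>0$ under (A1)–(A3) and a further assumption (A5). That assumption requires $\phi(L)^{1-1/\alpha}M(L)^{1/\alpha}\to0$ for some $\alpha>1$, where $M(L)$ bounds a conditional $\alpha$-th moment of a rescaled approximate regeneration time. It is verified there for non-nestling walks, and for exponential mixing with Kalikow drift close to 1. Section 6 of [CZ] asks whether the law of large numbers holds in the whole range of Kalikow's condition. Guerra and Ramírez [GR] avoid (A5) under a polynomial ballisticity condition, but obtain an asymptotic direction rather than a velocity.

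*Strong mixing.* For Dobrushin–Shlosman strong-mixing Gibbs fields, Rassoul-Agha [R1] proved the law of large numbers under Kalikow's condition. Weaker ballisticity conditions are treated in [Gue, GVV]. Without a ballisticity condition, the best result I know for dependence of infinite range is that of Guo [Guo], extending [R2]. He assumes uniform ellipticity and a Markov field whose conditional densities satisfy an exponential strong-mixing bound. He proves that $X_n/n$ converges and that the limit has at most two values. His mixing assumption implies (CM$_\ell$) for all $\ell$, with an exponential rate.

*Independence and finite range.* For i.i.d. environments, convergence is due to Sznitman and Zerner [SZ, Z]. The limit is deterministic when the directional zero–one law holds. That law is proved in [ZM] for $d=2$. The recent preprints [O1, O2] prove it for $d\ge3$, in elliptic i.i.d. environments and in uniformly elliptic finite-range dependent ones.

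*Counterexamples.* Some hypothesis on dependence is needed. There are uniformly elliptic, polynomially mixing environments in which the walk has positive probability of escaping at linear speed in each of two opposite directions [BZZ]. (The preprint [Gh] claims a deterministic velocity in all uniformly elliptic ergodic environments. This conflicts with [BZZ] and is not used here.)

### New results

Let $F_\ell=\{\limsup_n X_n\cdot\ell/n>0\}$.

**Theorem 1.** Assume (CM$_\ell$) or (FF).

(a) Almost surely on $F_\ell$, the vector $X_n/n$ converges. Its limit lies in a deterministic countable set.

(b) If (E$_\ell$) holds and $\mathbb P(F_\ell)>0$, there is a deterministic $v$ with $v\cdot\ell>0$ such that $X_n/n\to v$ a.s. on $F_\ell$.

(c) If (CM$_\ell$) and (UE$_\ell$) hold and $\mathbb P(F_\ell)>0$, then almost surely either $X_n/n\to v$ or $X_n\cdot\ell\to-\infty$.

(d) Let $c_\ell$ be the essential supremum of $\limsup_n (X_n\cdot\ell)^+/n$. If (CM$_\ell$) holds, then for every $t>c_\ell$,
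$$\limsup_{n\to\infty}\frac1n\log\mathbb P\Big(\max_{k\le n}X_k\cdot\ell\ge tn\Big)<0.$$

The first corollary answers the question of [CZ], for arbitrarily slow mixing. It also gives a necessary and sufficient condition for the conclusion of their theorem.

**Corollary 2.** (i) Assume (CM$_\ell$) or (FF), together with (E$_\ell$) and (K$_\ell$). Then $X_n/n\to v$ a.s., where $v$ is deterministic and $v\cdot\ell\ge\delta$. In particular this holds under (A1)–(A3) of [CZ], without (A5).

(ii) Assume (CM$_\ell$) and (UE$_\ell$). Then $X_n/n$ converges a.s. to a deterministic $v$ with $v\cdot\ell>0$ if and only if $\mathbb P(F_\ell)>0$ and $\mathbb P(X_n\cdot\ell\to-\infty)=0$.

The second corollary has no drift assumption.

**Corollary 3.** Assume (FF), or (CM$_\ell$) for every $\ell$.

(i) The limit $V=\lim X_n/n$ exists a.s. and has a purely atomic law.

(ii) Suppose the walk is nearest-neighbour and elliptic. Then $V$ has at most two nonzero values. If there are two, each is a negative multiple of the other.

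(iii) Suppose (CM$_\ell$) holds for every $\ell$ and the walk is nearest-neighbour and uniformly elliptic. Put $A_u=\{X_n\cdot u\to\infty\}$. Then either $V=0$ a.s., or there are $v\ne0$ and $c\ge0$ such that $\mathbb P(A_v\cup A_{-v})=1$ and $V=v1_{A_v}-cv1_{A_{-v}}$ a.s.

Part (iii) extends the conditional law of large numbers of [R2, Guo] from exponentially strong-mixing Markov fields to fields that are only cone mixing in each direction. These include all weak-mixing Gibbs fields [CZ, Section 4].

I do not prove the directional zero–one law for these environments. Whether two values can actually occur in (iii) is left open. In particular I do not extend [O2], or Guo's additional result that at most one value is nonzero when $d\ge5$.

### Method

The proof uses no regeneration times. Along a single trajectory we average the conditional laws of the environment seen from the walk, and pass to a stationary limit. The ergodic theorem gives the limit process a velocity. At record times, distant forward cones have nearly the law $P$. This lets us transfer the velocity back to the original trajectory, using Lusin's theorem and Lévy's zero–one law.

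Stationary limits of the walk seen from its current position are used in [V, R2]. The idea of comparing an invariant measure with $P$ only on forward regions appears in [R1]. Lemma 8 is a standard greedy lattice animal estimate [CGGK, M], which we prove in the form needed.

## 2. The environment ahead of a record

From now on $\zeta$ is rational and $r$ is a positive integer. Put
$$m_n=\max_{0\le k\le n}X_k\cdot\ell,\qquad w_k=m_k-m_{k-1}\in[0,b].$$
Then $w_k>0$ exactly when $X_j\cdot\ell<X_k\cdot\ell$ for all $j<k$. Since $m_k\ge X_k\cdot\ell$,
$$w_{k+1}+\dots+w_{k+N}\le\max_{0\le j\le N}(X_{k+j}-X_k)\cdot\ell. \tag{1}$$

Under (CM$_\ell$), let $\mathcal H_k=\sigma(X_0,\dots,X_k)$. Under (FF), we include $\xi$ in the probability space and let $\mathcal H_k$ also contain $R_{X_j}$ and $\xi|_{Q(X_j,R_{X_j})}$ for $j<k$. In both cases the quenched Markov property shows that, given $\mathcal H_k$ and $\omega$, the path $(X_{k+j}-X_k)_{j\ge0}$ has law $P^0_{\theta_{X_k}\omega}$.

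Let $\pi_k$ be a regular conditional law of $\theta_{X_k}\omega$ given $\mathcal H_k$, and set
$$\Delta_k(r,\zeta)=\sup_{B\in\mathcal F(C_{r,\zeta})}|\pi_k(B)-P(B)|.$$
The supremum can be taken over a countable generating algebra, so it is measurable.

**Proposition 4.** Under (CM$_\ell$) or (FF), almost surely, for every $\zeta$,
$$\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\sum_{k=1}^nw_k\Delta_k(r,\zeta)=0.$$

*Proof under* (CM$_\ell$). Let $\gamma=(x_0,\dots,x_k)$ be a path of positive annealed probability with $w_k>0$. On the event that the walk begins with $\gamma$,
$$\pi_k(B)=\frac{E[P^0_\omega(\gamma)\,1_B(\theta_{x_k}\omega)]}{E[P^0_\omega(\gamma)]}.$$
The weight $P^0_\omega(\gamma)$ is nonnegative and depends only on sites $x$ with $(x-x_k)\cdot\ell<0$. Stationarity and the definition of $\phi_\zeta$ give
$$\Delta_k(r,\zeta)\le\phi_\zeta(r)\quad\text{a.s. on }\{w_k>0\}. \tag{2}$$
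The claim follows. ∎

The proof under (FF) is in Section 6.

## 3. Stationary limit laws

### Velocities inside cones

For any path, $V$ denotes its limiting velocity. The event $\{V\in D\}$ includes the existence of the limit. Put
$$\mathbb H=\{v:v\cdot\ell>0\},\qquad \mathbb H_\zeta=\{v:v\cdot\ell>\zeta|v|\},$$
so that $\mathbb H_\zeta\uparrow\mathbb H$ as $\zeta\downarrow0$. A path with velocity in $\mathbb H_\zeta$ eventually stays in any given translate of $C_{0,\zeta}$. It also lies entirely in $C_{-s,\zeta}$ for large $s$.

For Borel $D\subset\mathbb H$ define
$$h_D(\omega)=P^0_\omega(V\in D),\qquad\lambda(D)=\mathbb P(V\in D),$$
$$g_x(\omega)=g_x^{D,r,\zeta}(\omega)=P^x_\omega\big(V\in D,\ X_n\in C_{r,\zeta}\text{ for all }n\ge0\big).$$
The function $g_x$ is $\mathcal F(C_{r,\zeta})$-measurable. By stationarity, $Eg_x\le\lambda(D)$. If $D\subset\mathbb H_\zeta$, the Markov property at time $N$ gives, for every $\omega$ and every $r$,
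$$h^N(\omega):=\sum_xP^0_\omega(X_N=x)\,g_x(\omega)\ \uparrow\ h_D(\omega)\qquad(N\to\infty). \tag{3}$$
For any $a\in\mathcal E$ and $j\ge1$ it also gives
$$h_D(\omega)\ge g_{ja}(\omega)\prod_{i=0}^{j-1}\omega_{ia}(a). \tag{4}$$

**Lemma 5.** Let $a\in\mathcal E$ with $a\cdot\ell>0$, and suppose $\lambda(D)>0$. There are $\zeta$ and $p>0$ such that, for every $r$, some $j\ge1$ satisfies $E[g^{D,r,\zeta}_{ja}]\ge p$.

*Proof.* Choose $\zeta$ with $a\in\mathbb H_\zeta$ and $\lambda(D\cap\mathbb H_\zeta)>0$. Then choose $s$ with
$$p:=\mathbb P(V\in D,\ X_n\in C_{-s,\zeta}\text{ for all }n)>0.$$
For large $j$, the vector $ja-(r+s)\ell$ lies in the convex cone $C_{0,\zeta}$. Hence $ja+C_{-s,\zeta}\subset C_{r,\zeta}$, and stationarity gives the claim. ∎

### Limit laws

Let $\mathcal Z$ be the compact metrizable space of triples $z=(\eta,Y,u)$, where $\eta\in\Omega$, $Y=(Y_j)_{j\ge0}$ is a path from $0$ with steps in $\mathcal E$, and $u=(u_j)_{j\ge0}$ has entries in $[0,b]$. The shift
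$$Tz=\big(\theta_{Y_1}\eta,\ (Y_{j+1}-Y_1)_{j\ge0},\ (u_{j+1})_{j\ge0}\big)$$
is continuous. The *record measure* of a probability measure $\mu$ on $\mathcal Z$ is the measure on $\Omega$ given by
$$\nu(B)=\mu[u_01_B(\eta)].$$
Its total mass $|\nu|$ is at most $b$.

Call $\mu$ a *limit law* if the following hold.

* **(L1)** $\mu$ is $T$-invariant.
* **(L2)** Given $\eta$, the path $Y$ has law $P^0_\eta$.
* **(L3)** Almost surely, $u_1+\dots+u_N\le\max_{0\le j\le N}Y_j\cdot\ell$ for all $N$.
* **(L4)** For each $\zeta$ there are numbers $\varepsilon_\zeta(r)$, tending to $0$ as $r\to\infty$, such that $\nu(B)\le|\nu|P(B)+\varepsilon_\zeta(r)$ for all $B\in\mathcal F(C_{r,\zeta})$.

Let $\mu$ be a limit law. By (L4), for each fixed $\zeta$,
$$B_r\in\mathcal F(C_{r,\zeta})\text{ and }P(B_r)=0\text{ for all }r\quad\Longrightarrow\quad\nu\Big(\bigcap_rB_r\Big)=0. \tag{5}$$
By Birkhoff's theorem, $V=\lim Y_N/N$ and $\rho=\lim(u_1+\dots+u_N)/N$ exist $\mu$-a.s. Moreover $\rho$ is the conditional expectation of $u_0$ given the invariant $\sigma$-field. By (L3),
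$$0\le\rho\le(V\cdot\ell)^+. \tag{6}$$
Since $V$ is invariant,
$$\beta(D):=\mu[u_01_{\{V\in D\}}]=\mu[\rho1_{\{V\in D\}}]. \tag{7}$$
Thus $\beta$ is a measure of mass $|\nu|$, and by (6) it is carried by $\mathbb H$.

**Proposition 6.** Let $\mu$ be a limit law and let $D\subset\mathbb H$ be Borel.

(i) If $\beta(D)>0$, then $\nu(h_D)>0$.

(ii) If $\nu(h_D)>0$, then $\lambda(D)>0$.

(iii) Assume (E$_\ell$) and $|\nu|>0$. If $\lambda(D)>0$, then $\nu(h_D)>0$.

*Proof.* (i) By (L2), $\mu(V\in D,\ h_D(\eta)=0)=0$. Therefore $\beta(D)\le\nu(\{h_D>0\})$.

(ii) By monotone convergence we may assume $D\subset\mathbb H_\zeta$. Suppose $\lambda(D)=0$. Then
$$B_r=\bigcup_x\{g^{D,r,\zeta}_x>0\}$$
is a $P$-null event in $\mathcal F(C_{r,\zeta})$. By (3) it contains $\{h_D>0\}$, for every $r$. Now (5) gives $\nu(h_D)=0$.

(iii) Let $a$ be the step in (E$_\ell$). We first show that
$$\eta_x(a)>0\text{ for all }x\in\mathbb Z^d,\quad\text{for $\nu$-a.e. }\eta. \tag{8}$$
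Let $d\hat\mu=u_0\,d\mu$. Apply (5) to the events $\{\eta_y(a)=0\text{ for some }y\in C_{r,\zeta}\}$. It follows that for $\hat\mu$-a.e. $z$ and every $\zeta$, there is $r$ such that $\eta_y(a)>0$ throughout $C_{r,\zeta}$. Also, $\hat\mu$-a.e., $V\in\mathbb H_\zeta$ for some $\zeta$. Hence, for fixed $x$ and $\hat\mu$-a.e. $z$, we have $\eta_{Y_n+x}(a)>0$ for all large $n$.

In other words, $T^nz$ visits $G_x=\{\eta_x(a)=0\}$ only finitely often. By Poincaré recurrence, $\mu$-a.e. point of $G_x$ returns to $G_x$ infinitely often. Since $\hat\mu\ll\mu$, we get $\hat\mu(G_x)=0$. This proves (8).

Now take $\zeta$ and $p$ from Lemma 5. Choose $r$ with $\varepsilon_\zeta(r)<p|\nu|$, and then $j$ as in that lemma. Since $0\le g_{ja}\le1$, we have $P(g_{ja}=0)\le1-p$. By (L4), $\nu(\{g_{ja}=0\})<|\nu|$. Together with (4) and (8), this gives $\nu(h_D)>0$. ∎

The next lemma produces limit laws. Its second assertion allows us to pass to the limit in the functions $h_D$, which need not be continuous.

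**Lemma 7.** Let $\mu^i\to\mu$ weakly, where each $\mu^i$ satisfies (L2) and (L3) and has record measure $\nu^i$. Suppose that $\mu^i(f\circ T)-\mu^i(f)\to0$ for all $f$ in a dense subset of $C(\mathcal Z)$. Suppose also that, for each $\zeta$,
$$\varepsilon_\zeta(r):=\limsup_{i\to\infty}\sup_{B\in\mathcal F(C_{r,\zeta})}\big(\nu^i(B)-|\nu^i|P(B)\big)\longrightarrow0\qquad(r\to\infty). \tag{9}$$
Then $\mu$ is a limit law. Moreover, for every $\zeta$ and every Borel $D\subset\mathbb H_\zeta$,
$$\liminf_{i\to\infty}\nu^i(h_D)\ge\nu(h_D). \tag{10}$$

*Proof.* Property (L1) follows from the continuity of $T$. Property (L2) says that the functions
$$f(\eta)\big(1_{\{Y\text{ begins with }\gamma\}}-P^0_\eta(\gamma)\big)$$
have integral zero, for all $f\in C(\Omega)$ and all finite paths $\gamma$. These functions are continuous, so (L2) passes to the limit. Property (L3) says that a closed set has full measure, so it passes to the limit too.

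Since $u_0$ is continuous, $\nu^i\to\nu$ weakly. The portmanteau theorem and (9) give the inequality in (L4) when $B$ is the preimage of an open subset of $\Sigma^{C_{r,\zeta}\cap\mathbb Z^d}$. Outer regularity of the marginal of $P$ on this space extends it to all $B\in\mathcal F(C_{r,\zeta})$.

To prove (10), fix $\epsilon>0$. Choose $r$ with $\varepsilon_\zeta(r)<\epsilon$. By (3), choose $N$ with $\nu(h^N)\ge\nu(h_D)-\epsilon$. Only the finitely many $x$ with $|x|\le bN$ contribute to $h^N$. By Lusin's theorem there are continuous functions $\tilde g_x:\Omega\to[0,1]$, depending only on the coordinates in $C_{r,\zeta}$, such that
$$B=\bigcup_{|x|\le bN}\{\tilde g_x\ne g_x\}$$
has $P(B)<\epsilon$. Since $B\in\mathcal F(C_{r,\zeta})$, both $\nu(B)$ and $\limsup_i\nu^i(B)$ are at most $(b+1)\epsilon$.

The function $f(\omega)=\sum_xP^0_\omega(X_N=x)\tilde g_x(\omega)$ is continuous, and $|f-h^N|\le1_B$. Using $h_D\ge h^N$, we obtain
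$$\liminf_i\nu^i(h_D)\ge\nu(f)-(b+1)\epsilon\ge\nu(h_D)-(2b+3)\epsilon.$$
Let $\epsilon\to0$. ∎

## 4. Proof of Theorem 1

### Averaging along the trajectory

For $k\ge1$ let
$$Z_k=\big(\theta_{X_k}\omega,\ (X_{k+j}-X_k)_{j\ge0},\ (w_{k+j})_{j\ge0}\big)\in\mathcal Z,$$
so that $Z_{k+1}=TZ_k$. Let $\Pi_k$ be a regular conditional law of $Z_k$ given $\mathcal H_k$, and define the random probability measures
$$\mu_n=\frac1n\sum_{k=1}^n\Pi_k.$$
Almost surely, every $\Pi_k$ satisfies (L2) by the Markov property and (L3) by (1). Hence so does every $\mu_n$. Since $w_k$ is $\mathcal H_k$-measurable, the record measure of $\mu_n$ is
$$\nu_n=\frac1n\sum_{k=1}^nw_k\pi_k,\qquad|\nu_n|=\frac{m_n}n.$$
Consequently
$$\sup_{B\in\mathcal F(C_{r,\zeta})}\big(\nu_n(B)-|\nu_n|P(B)\big)\le\frac1n\sum_{k=1}^nw_k\Delta_k(r,\zeta). \tag{11}$$

For $f\in C(\mathcal Z)$, the variables
$$\Pi_{k+1}(f)-\Pi_k(f\circ T)=\mathbb E[f(Z_{k+1})\mid\mathcal H_{k+1}]-\mathbb E[f(Z_{k+1})\mid\mathcal H_k]$$
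are bounded martingale differences. Their sum over $1\le k\le n$ differs from $n(\mu_n(f)-\mu_n(f\circ T))$ by at most $2\|f\|_\infty$. By Azuma's inequality, for each $\epsilon>0$ there are $c,C>0$, depending on $f$ and $\epsilon$, with
$$\mathbb P\big(|\mu_n(f)-\mu_n(f\circ T)|>\epsilon\big)\le Ce^{-cn}. \tag{12}$$
Fix a dense sequence $(f_j)$ in $C(\mathcal Z)$. By the Borel–Cantelli lemma, almost surely,
$$\mu_n(f_j)-\mu_n(f_j\circ T)\to0\quad\text{for every }j. \tag{13}$$

Let $\mathcal D$ be the countable family of open balls with rational centre and radius whose closure lies in $\mathbb H$. Each such ball lies in some $\mathbb H_\zeta$. By Lévy's zero–one law, almost surely,
$$\pi_k(h_D)=\mathbb P(V\in D\mid\mathcal H_k)\to1_{\{V\in D\}}\quad\text{for every }D\in\mathcal D. \tag{14}$$

### Parts (a) and (b)

Fix an outcome in $F_\ell$ for which Proposition 4 and all the almost sure statements above hold. We call its path *the trajectory*. By compactness there is a subsequence along which $m_n/n$ has a positive limit and $\mu_n$ converges weakly to some $\mu$.

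By (11), (13) and Proposition 4, Lemma 7 applies. So $\mu$ is a limit law, and $|\nu|>0$. For $D\in\mathcal D$ we claim that
$$\nu(h_D)>0\quad\Longrightarrow\quad\text{the trajectory has a velocity, which lies in }D. \tag{15}$$
Indeed, if the conclusion fails, (14) gives
$$\nu_n(h_D)\le\frac bn\sum_{k=1}^n\pi_k(h_D)\to0.$$
Then $\nu(h_D)=0$ by (10).

Since $\beta(\mathbb H)=|\nu|>0$, the support of $\beta$ contains a point $v\in\mathbb H$. Every $D\in\mathcal D$ containing $v$ has $\beta(D)>0$. By Proposition 6(i) and (15), the trajectory has a velocity lying in every such $D$. Its velocity is therefore $v$.

This holds for every point of $\mathbb H$ in the support of $\beta$, so there is only one such point. Thus $\beta(\{v\})>0$. By Proposition 6(i) and (ii), $\lambda(\{v\})>0$. So $v$ is one of the countably many atoms of the deterministic measure $\lambda$. This proves (a).

Now assume (E$_\ell$) and $\mathbb P(F_\ell)>0$. Fix an atom $v_*\in\mathbb H$ of $\lambda$. For any outcome as above and any $D\in\mathcal D$ containing $v_*$, Proposition 6(iii) gives $\nu(h_D)>0$. By (15), the trajectory has velocity $v_*$. This proves (b).

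### Part (c)

Apply Lemma 5 with $D=\{v\}$. Choose $r$ with $\phi_\zeta(r)\le p/2$, and then $j$ as in the lemma. By (2) and (4), almost surely on $\{w_k>0\}$,
$$\mathbb P(V=v\mid\mathcal H_k)\ge\kappa^j\pi_k(g_{ja})\ge\kappa^jp/2.$$
On $\{\sup_nX_n\cdot\ell=\infty\}$ there are infinitely many such $k$. Lévy's law gives $V=v$ a.s. on this event.

Next fix an integer $N\ge1$ and an integer $j>2N/(a\cdot\ell)$. Whenever $X_k\cdot\ell\ge-N$, we have
$$\mathbb P\big(\sup_nX_n\cdot\ell>N\mid\mathcal H_k\big)\ge\kappa^j.$$
By Lévy's law again, almost surely on $\{\sup_nX_n\cdot\ell\le N\}$ we have $X_k\cdot\ell<-N$ for all large $k$. This holds for every $N$. Hence $X_k\cdot\ell\to-\infty$ a.s. on $\{\sup_nX_n\cdot\ell<\infty\}$.

### Part (d)

Suppose the assertion fails for some $t>c_\ell$. Then $\mathbb P(m_n\ge tn)=e^{-o(n)}$ along a subsequence. Comparing with (12), we can find for each $i$ a time $n_i\ge i$ and an outcome, outside all the null sets above, for which
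$$m_{n_i}\ge tn_i,\qquad|\mu_{n_i}(f_j)-\mu_{n_i}(f_j\circ T)|\le1/i\quad(j\le i).$$
Let $\mu^i$ be the value of $\mu_{n_i}$ at this outcome, and pass to a weakly convergent subsequence. By (2) and (11), condition (9) holds with $\varepsilon_\zeta(r)\le b\phi_\zeta(r)$. So the limit $\mu$ is a limit law with $|\nu|\ge t$.

The set $D=\{y:y\cdot\ell>c_\ell\}\subset\mathbb H$ has $\lambda(D)=0$. By Proposition 6(i) and (ii), $\beta(D)=0$. By (7), $\rho=0$ a.s. on $\{V\in D\}$. By (6), $\rho\le c_\ell$ elsewhere. Thus $|\nu|=\mu[\rho]\le c_\ell<t$, a contradiction. ∎

## 5. Proofs of the corollaries

*Proof of Corollary 2.* Let $\sigma_j=\inf\{n:X_n\cdot\ell\ge j\}$ for $j\ge1$. Apply (K$_\ell$) to $U=\{x:|x|\le N,\ x\cdot\ell<j\}$. This gives $\mathbb ET_U\le(j+b)/\delta$. As $N\to\infty$ we have $T_U\uparrow\sigma_j$, so $\mathbb E\sigma_j\le(j+b)/\delta$. By Fatou's lemma,
$$\mathbb E\big[\liminf_j\sigma_j/j\big]\le1/\delta.$$
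Hence $\mathbb P(F_\ell)=1$, and Theorem 1(b) gives $X_n/n\to v$ a.s. Then $\sigma_j/j\to1/(v\cdot\ell)$, so $v\cdot\ell\ge\delta$.

It remains to check that (A2) and (A3) of [CZ] imply (K$_\ell$). The walk there is nearest-neighbour, so we may replace $U$ by its connected component containing $0$. Condition (A2) gives $\mathbb ET_U<\infty$. Let $N_U(x)$ count the visits to $x$ before $T_U$, and let $\mathsf d_x=\sum_e\omega_x(e)e$ be the local drift. With $\ell$ normalized, (A3) states that for $x\in U$,
$$\mathbb E[N_U(x)\,\mathsf d_x\cdot\ell\mid\mathcal F(U^c)]\ge\delta\,\mathbb E[N_U(x)\mid\mathcal F(U^c)].$$
Take expectations and sum over $x\in U$. Optional stopping for the quenched martingale $X_n-\sum_{k<n}\mathsf d_{X_k}$ turns the result into (K$_\ell$). This proves (i).

In (ii), necessity is immediate and sufficiency is Theorem 1(c). ∎

*Proof of Corollary 3.* (i) Apply Theorem 1(a) in the $2d$ signed coordinate directions. Outside the union of the corresponding events $F_\ell$, we have $X_n/n\to0$.

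(ii) Ellipticity gives (E$_\ell$) for every $\ell$. Two nonzero values of $V$ that are not negative multiples of each other lie in a common half-space $\{y\cdot\ell>0\}$. By Theorem 1(b) they are equal. Three nonzero vectors cannot be pairwise negative multiples, so there are at most two nonzero values.

(iii) Suppose $v\ne0$ is a value of $V$, and let $\ell=v/|v|$. By Theorem 1(c), almost surely either $V=v$ or $A_{-v}$ occurs. If $V$ has a second nonzero value $-cv$, then Theorem 1(c) in direction $-\ell$ shows that $V=-cv$ a.s. on $A_{-v}$. Otherwise $V=0$ a.s. on $A_{-v}$. ∎

## 6. Finitary factors

We now prove Proposition 4 under (FF). Fix $\zeta$, and put $c=\zeta/(4\sqrt d)$ and $K=2/c$. Constants $C$ are deterministic and may depend on $d,b,\zeta,\chi$ and the law of $R_0$.

For $s\in\{1,2,4,\dots\}$, partition $\mathbb Z^d$ into the *$s$-cubes* $sy+[0,s)^d$, $y\in\mathbb Z^d$. Call an $s$-cube *heavy* if it contains a site $x$ with $R_x>s$. Let $N(s,n)$ be the maximum, over all $n$-step paths from $0$ with steps in $\mathcal E$, of the number of heavy $s$-cubes within distance $Ks$ of the path.

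**Lemma 8.** Almost surely, for all large $n$ and all dyadic $s\le n$,
$$N(s,n)\le C\big(ns^{-1-\chi/d}+\log n\big).$$

*Proof.* Put $q=\lceil s^{\chi/d}\rceil$, $L=sq$ and $J=\lfloor n/L\rfloor+1$. A given cube is heavy with probability at most
$$s^dP(R_0>s)\le Cs^{-\chi}\le Cq^{-d}.$$
This event depends only on $\xi$ within sup-distance $s$ of the cube. So these events are independent within each of the $3^d$ classes of $y$ modulo 3.

The *skeleton* of a path $(x_k)_{k\le n}$ is the sequence $y_i=\lfloor x_{iL}/L\rfloor\in\mathbb Z^d$, $0\le i<J$. Its increments are bounded by a constant, so there are at most $C^J$ skeletons. Every $s$-cube within distance $Ks$ of the path lies within distance $CL$ of some $Ly_i$.

For a fixed skeleton there are at most $CJq^d$ cubes with this last property. Let $W$ count the heavy ones. Hölder's inequality over the $3^d$ classes gives
$$Ee^W\le\exp\big(3^{-d}(e^{3^d}-1)\cdot CJq^d\cdot Cq^{-d}\big)\le e^{CJ}.$$
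Markov's inequality and a union bound over skeletons now give
$$P\big(N(s,n)>CJ+3\log n\big)\le n^{-3}$$
for a suitable $C$. Sum over dyadic $s\le n$ and apply the Borel–Cantelli lemma. ∎

**Step 1: a pointwise bound on $\Delta_k$.** Let $\Lambda_k=\bigcup_{j<k}Q(X_j,R_{X_j})$. Given $\xi$, the probability that the walk begins with $x_0,\dots,x_k$ and meets the radii $n_0,\dots,n_{k-1}$ is
$$\prod_{j<k}1_{\{R_{x_j}=n_j\}}\,\omega_{x_j}(x_{j+1}-x_j).$$
This depends only on $\xi$ in $\bigcup_{j<k}Q(x_j,n_j)$. Hence, given $\mathcal H_k$, the field $\xi$ outside $\Lambda_k$ is still i.i.d. with its original law.

Resample $\xi$ independently on $\Lambda_k$, and denote the resulting environment and radii by $\omega'$ and $R'$. Given $\mathcal H_k$, the resampled field is i.i.d., so $\theta_{X_k}\omega'$ has law $P$. Also $\omega'_y=\omega_y$ whenever $Q(y,R'_y)$ misses $\Lambda_k$. Therefore
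$$\Delta_k(r,\zeta)\le\sum_{y\in (X_k+C_{r,\zeta})\cap\mathbb Z^d}\psi\big(\operatorname{dist}_\infty(y,\Lambda_k)\big),\qquad\psi(t):=P(R_0\ge t). \tag{16}$$

If $x\cdot\ell\le0$ and $y\in C_{r,\zeta}$, then $|x-y|\ge y\cdot\ell\ge\max(r,\zeta|y|)$. Since $|x|\le|x-y|+|y|$, it follows that
$$|x-y|_\infty\ge c\,(r+|x|+|y|). \tag{17}$$

Call a site $z$ *$r$-bad* if $R_x>c(r+|x-z|)$ for some $x\in\mathbb Z^d$. Suppose that $w_k>0$ and $X_k$ is not $r$-bad. Applying (17) with the origin at $X_k$ gives $\operatorname{dist}_\infty(y,\Lambda_k)\ge c|y-X_k|$ for every $y$ in (16). Thus, on $\{w_k>0\}$,
$$\Delta_k(r,\zeta)\le1_{\{X_k\text{ is $r$-bad}\}}+\sum_{y\in\mathbb Z^d,\ |y|\ge r}\psi(c|y|). \tag{18}$$
The last sum tends to $0$ as $r\to\infty$, because $E[R_0^d]<\infty$.

**Step 2: bad records have small total weight.** Let $\alpha=d/(d+\chi)<1$. The moment assumption gives $\sum_xP(R_x>|x|^\alpha)<\infty$. So almost surely there is a finite random $A$ with $R_x\le A+|x|^\alpha$ for all $x$.

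Fix $r\ge1/c$. Suppose that $X_k$ is $r$-bad for some $k\le n$, with witness $x$. Then $c|x-X_k|<A+|x|^\alpha$ and $|X_k|\le bn$. For large $n$ this forces $|x|\le2bn$, and hence $R_x\le Cn^\alpha$. Choose the dyadic $s$ with $s<R_x\le2s$. Then
$$cr/2\le s\le Cn^\alpha,\qquad|x-X_k|\le Ks,$$
and the $s$-cube containing $x$ is heavy.

For a fixed $s$-cube, consider the times $k$ at which $w_k>0$ and $X_k$ is within distance $Ks$ of the cube. The intervals $(m_{k-1},m_k]$ are disjoint and have lengths $w_k\le b$. Their right endpoints $X_k\cdot\ell$ lie in an interval of length $Cs$. So the sum of $w_k$ over these times is at most $Cs$.

By Lemma 8, almost surely for all large $n$,
$$\sum_{k=1}^nw_k1_{\{X_k\text{ is $r$-bad}\}}\le\sum_{\substack{s\text{ dyadic}\\ cr/2\le s\le Cn^\alpha}}Cs\,N(s,n)\le C\big(nr^{-\chi/d}+n^\alpha\log n\big).$$
Divide by $n$, let $n\to\infty$, and then let $r\to\infty$. Together with (18), this proves Proposition 4. ∎

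## 7. Two examples

**(FF) does not imply cone mixing.** Let $\xi$ consist of independent fair bits, and let $R_x$ be the sup-distance from $x$ to the nearest 1. Let $\omega_x$ be an injective function of $R_x$. Then (FF) holds. For a lattice point $y\in C_{r,\zeta}$ and $N\ge|y|_\infty$, the event $\{R_0\ge2N\}$ has positive probability and implies $\{R_y\ge N\}$. The probability of the latter event tends to $0$ as $N\to\infty$. Hence $\phi_\zeta(r)=1$ for all $r$, $\zeta$ and $\ell$.

**(E$_\ell$) cannot be dropped from Theorem 1(b) or Corollary 2(i).** Holroyd and Liggett [HL] constructed a stationary 1-dependent process on $\mathbb Z$ with values in $\{1,2,3,4\}$ in which adjacent values always differ. Its local maxima and minima alternate, at distances at most 3, and have a common density $p>0$.

From a local maximum, let the walk jump right to the next local maximum. From a local minimum, let it jump right to the next local minimum but one. From any other site, let it jump by $+1$. This environment has bounded jumps, finite range of dependence, and drift at least 1 everywhere. By the ergodic theorem, the velocity equals $1/p$ or $2/p$, each with positive probability.

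## References

[BZZ] M. Bramson, O. Zeitouni, M. Zerner, Shortest spanning trees and a counterexample for random walks in random environments, *Ann. Probab.* 34 (2006).

[CGGK] J. T. Cox, A. Gandolfi, P. Griffin, H. Kesten, Greedy lattice animals I: upper bounds, *Ann. Appl. Probab.* 3 (1993).

[CZ] F. Comets, O. Zeitouni, A law of large numbers for random walks in random mixing environments, *Ann. Probab.* 32 (2004), 880–914; arXiv:math/0205296.

[Gh] A. Ghosh, Ergodic theorems for random walks in random environments, arXiv:2601.04161.

[Gue] E. Guerra, On the transient (T) condition for random walk in mixing environment, arXiv:1711.01258.

[GR] E. Guerra, A. F. Ramírez, Asymptotic direction for random walks in mixing random environments, arXiv:1610.04902.

[GVV] E. Guerra, G. Valle, M. E. Vares, Polynomial ballisticity conditions in mixing environments, arXiv:1911.01401.

[Guo] X. Guo, On the limiting velocity of random walks in mixing random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014), 375–402.

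[HL] A. E. Holroyd, T. M. Liggett, Finitely dependent coloring, *Forum Math. Pi* 4 (2016).

[M] J. B. Martin, Linear growth for greedy lattice animals, *Stochastic Process. Appl.* 98 (2002).

[O1] OpenAI, A directional zero–one law under strict ellipticity, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, A directional zero–one law for finite-range-dependent random environments, preprint, October 2026, github.com/openai/math.

[R1] F. Rassoul-Agha, The point of view of the particle on the law of large numbers for random walks in a mixing random environment, *Ann. Probab.* 31 (2003), 1441–1463.

[R2] F. Rassoul-Agha, On the zero-one law and the law of large numbers for random walk in mixing random environment, *Electron. Commun. Probab.* 10 (2005), 36–44.

[SZ] A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999), 1851–1869.

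[V] S. R. S. Varadhan, Large deviations for random walks in a random environment, *Comm. Pure Appl. Math.* 56 (2003).

[Z] M. Zerner, A non-ballistic law of large numbers for random walks in i.i.d. random environment, *Electron. Commun. Probab.* 7 (2002).

[ZM] M. Zerner, F. Merkl, A zero-one law for planar random walks in random environment, *Ann. Probab.* 29 (2001).
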